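# Nilpotency, linearization, and rationality in polynomial differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three recognition problems for systems of polynomial ordinary differential equations (ODEs) in any number of variables. They ask whether the general solution is polynomial in time, whether the system has an exact finite-dimensional linearization, and whether the general orbit is a rational curve. We prove that all three are decidable. The first result settles the Recognition Problem for locally nilpotent derivations. The third settles the genus zero case of Poincaré's problem of algebraic integrability in every dimension. The proofs rest on a chain of modules generated by the differentials of successive Lie derivatives. Over a suitable valuation ring this chain yields a short linear relation, which confines the asymptotic data of the general solution to a computable finite set.

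## 1. Introduction

A system of polynomial ODEs $\dot x_i=F_i(x_1,\dots,x_n)$ determines a derivation $D=\sum_i F_i\,\partial/\partial x_i$, the Lie derivative. Boreale [3] treats $D$ as the transition function of a state machine whose states are polynomials. He decides whether $p$ vanishes along a solution by following the ideals generated by $p,Dp,D^2p,\dots$ until one derivative depends on the others. A single finite relation then controls the whole infinite behaviour.

We are interested in the *shape* of the solutions, and in particular in the following problems.

1. *Nilpotency*: decide whether the general solution is polynomial in time, that is, whether $D^jx_i=0$ for all $i$ and some $j$.
2. *Linearization*: decide whether the polynomials $D^jx_i$ span a finite-dimensional space. The system is then an exact projection of a linear one, and $D$ is called locally finite.
3. *Rationality*: decide whether the general orbit is a rational curve, and whether the general solution is a rational function of time.

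In each case a positive answer can be found by search. The difficulty is to know when to stop. The first problem is van den Essen's Recognition Problem. It was solved for two variables [6] and is recorded as open for three or more [7, 9]. To our knowledge, the other two have likewise been solved only in the plane, for first-order equations, or under structural hypotheses.

Our goal is to show that a chain of modules provides the missing bounds. We apply the Lie derivative to *differentials*, and take coefficients in a valuation ring that describes the general solution near a singularity (Section 3). The ring is unknown, but the resulting relation belongs to a finite list that can be written down in advance. Each relation on the list allows only finitely many limits (Section 4). Degrees and exponents are such limits, and this leads to algorithms for nilpotency and linearization (Section 5). For rationality we also need a finite-dimensional template for a logarithmic derivative (Section 6). We then give two examples (Section 7) and discuss related work (Section 8). Two technical proofs are deferred to Appendix A.

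To sum up, for systems of any dimension with algebraic coefficients, we give the following.

1. An algorithm that decides local nilpotency.
2. An algorithm that decides local finiteness and, when it holds, builds the linear system.
3. Algorithms that decide rationality of the general orbit and of the general solution.

## 2. Preliminaries

Let $k$ be the field of algebraic numbers. A *system* is a pair $(F,D)$. Here $F$ is a finitely generated field extension of $k$, given by generators and relations, and $D$ is a $k$-derivation, given by its values on the generators. We write $r$ for the transcendence degree of $F$. This covers polynomial and rational vector fields on irreducible varieties. Non-autonomous equations are covered by adding a variable with derivative $1$.

We use the following standard facts.

- Linear algebra over $F$, elimination, decomposition into irreducible components and normalization are effective. So is the computation of the space of rational functions on a normal projective variety with poles bounded by a given divisor (see [10]). The genus of a function field in one variable over a finitely generated extension of $k$ is computable [17].
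- Elements of a differential field are linearly dependent over its constants if and only if their Wronskian vanishes. A dependence can then be read off the Wronskian matrix. In particular, a nonzero linear equation of order at most $r$ has at most $r$ independent solutions.

Let $C$ be a second copy of $F$, regarded as a field of constants, namely the generic initial conditions. The *behaviour* of $f\in F$ is
$$f(t)=\sum_{j\ge0}\frac{D^jf}{j!}\,t^j\in C[[t]].$$
This is the morphism of [3], taken at the generic point. It is a ring homomorphism that turns $D$ into $d/dt$.

Extend $D$ to $F^+=F(t)$ by $Dt=1$. Fix a transcendence basis $x_1,\dots,x_r$ of $F$. Let $\partial_1,\dots,\partial_r$ be the dual derivations of $C$, acting on series coefficientwise.

**Lemma 2.1.** *The behaviour map extends to an embedding $F^+\subseteq C((t))$. The matrix of values of $\partial_1,\dots,\partial_r,d/dt$ on $x_1(t),\dots,x_r(t),t$ is invertible.*

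*Proof.* At $t=0$ the matrix is triangular with diagonal $1$. Hence it is invertible, and the $r+1$ series are algebraically independent over $k$. So $F[t]\to C[[t]]$ has zero kernel. ∎

When we study the behaviour of a single element $f$, we replace $F$ by the subfield $k(f,Df,D^2f,\dots)$. This subfield is generated by $f,\dots,D^rf$, so the replacement is effective.

## 3. Chains of differentials

In this section and the next, $F$ is any finitely generated field of transcendence degree $r$ over $k$, and $\theta$ is a $k$-derivation of $F$. In the applications $\theta$ is a multiple of $D$, such as $tD$.

**Definition 3.1 (expansion).** An *expansion* of $(F,\theta)$ consists of a field $L\supseteq F$, a valuation ring $\mathcal O\supseteq k$ of $L$ with maximal ideal $\mathfrak m$, an extension of $\theta$ to $L$, and $k$-derivations $\partial_1,\dots,\partial_r$ of $L$, such that:

- (E1) $\theta\mathcal O\subseteq\mathfrak m$, and $\xi\in\mathcal O\cdot\theta\xi$ for every $\xi\in\mathfrak m$;
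- (E2) each $\partial_i$ commutes with $\theta$ and preserves $\mathcal O$ and $\mathfrak m$;
- (E3) the restrictions of the $\partial_i$ to $F$ are linearly independent over $L$.

Informally, (E1) says that $\theta$ behaves like an Euler operator. Conditions (E2) and (E3) say that the expansion is valid for the *general* solution, so that it can be differentiated with respect to all parameters.

Let $y=(y_1,\dots,y_n)$ be a tuple in $F\cap\mathcal O$. Its *centre* is the irreducible subvariety of $k^n$ with ideal $\{p: p(y)\in\mathfrak m\}$. The dimension of the centre is the transcendence degree of the residues $\bar y_1,\dots,\bar y_n$.

Boreale's chain stops when a derivative depends on the earlier ones. We need the dependence in the opposite direction.

**Lemma 3.2.** *Suppose that $(\bar y_l)_{l\in I}$ is a transcendence basis of $k(\bar y)$. Then, in $L\otimes_F\Omega_{F/k}$, every $dy_i$ lies in the $\mathcal O$-module generated by*
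$$dy_l\quad(l\in I),\qquad d(\theta^jy_l)\quad(1\le l\le n,\ 1\le j\le r).\tag{1}$$

*Proof.* By (E3) we may identify $L\otimes\Omega_{F/k}$ with $L^r$, by sending $dz$ to $(\partial_1z,\dots,\partial_rz)$. Let $\theta$ act on $L^r$ componentwise. Then $\theta(dz)=d(\theta z)$ by (E2).

Let $i\notin I$. In characteristic zero there is a polynomial $p$ over $k$ such that $p(y_i,y_I)\in\mathfrak m$ and $(\partial p/\partial y_i)(y_i,y_I)$ is a unit. Differentiating and using (E2), we find $a_l\in\mathcal O$ with
$$\omega=dy_i-\sum_{l\in I}a_l\,dy_l\ \in\ \mathfrak m^{\oplus r}.$$

If $\xi$ is a nonzero component of $\omega$, write $\xi=b\,\theta\xi$ with $b\in\mathcal O$, by (E1). Then $(1-b\theta)\omega$ again has all its components in $\mathfrak m$, and it has fewer nonzero components. So $\omega$ is killed by a product of at most $r$ operators of the form $1-b\theta$. Since $\theta\mathcal O\subseteq\mathcal O$, expanding the product gives
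$$\omega=\sum_{j=1}^r c_j\,\theta^j\omega,\qquad c_j\in\mathcal O.$$
By the Leibniz rule, each $\theta^j\omega$ with $1\le j\le r$ lies in the module generated by (1). Hence so do $\omega$ and $dy_i$. ∎

## 4. Computing centres

**Theorem 4.1 (finiteness of centres).** *Given $(F,\theta)$ and $y\in F^n$, one can compute a finite list of irreducible subvarieties of $k^n$ that contains the centre of $y$ in every expansion with $y\in\mathcal O^n$.*

*Proof.* Consider all pairs $(I,S)$ with $I\subseteq\{1,\dots,n\}$, where $S$ is an $F$-linearly independent subfamily of (1) whose span contains every $dy_i$. For each pair compute the unique $b_{i\eta}\in F$ with
$$dy_i=\sum_{\eta\in S}b_{i\eta}\,\eta.\tag{2}$$
Let $B\subseteq F$ be the $k$-algebra generated by the $y_l$, the $\theta^jy_l$ for $1\le j\le r$, and the $b_{i\eta}$. Let $\mathfrak a$ be the ideal of $B$ generated by these $\theta^jy_l$. Let $Z_{I,S}\subseteq k^n$ be the closure of the image of $V(\mathfrak a)$ under $y$. The algorithm returns the irreducible components of all the $Z_{I,S}$.

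We first show that $\dim Z_{I,S}\le|I|$. Let $\mathfrak p\supseteq\mathfrak a$ be a prime of $B$. There is a regular local ring $\mathcal O'\subseteq\operatorname{Frac}B$, essentially of finite type over $k$, that dominates $B_{\mathfrak p}$. If $\mathfrak p=0$, take $\operatorname{Frac}B$. Otherwise take the local ring of an exceptional divisor dominating $V(\mathfrak p)$ in the normalized blow-up of $\mathfrak p$.

The module $\Omega_{\mathcal O'/k}$ is free, so it embeds in $\Omega_{F/k}$, and (2) holds in it. Map (2) to the differentials of the residue field of $\mathcal O'$. The forms $d(\theta^jy_l)$ go to zero. Thus the differential of every residue $\bar y_i$ is a combination of those with index in $I$. It follows that the images of the $y_i$ in $B/\mathfrak p$ have transcendence degree at most $|I|$, as claimed.

Now take an expansion, with centre $Z$, and choose $I$ as in Lemma 3.2. Let $S$ be a minimal subfamily of (1) that generates the same $\mathcal O$-module. It is linearly independent, because a relation could be divided by a coefficient of least valuation. By Lemma 3.2 the pair $(I,S)$ is among those considered, and $b_{i\eta}\in\mathcal O$. So $B\subseteq\mathcal O$, and $\mathfrak a\subseteq\mathfrak m$ by (E1). Hence $Z\subseteq Z_{I,S}$. Since $\dim Z=|I|$, it is a component. ∎

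For $g\in F$, let $\operatorname{Lim}_\theta(g)\subseteq k$ be the set of points that occur in the list for $y=(g)$. This set is finite and computable. Whenever $g\in c+\mathfrak m$ in some expansion, with $c\in k$, we have $c\in\operatorname{Lim}_\theta(g)$.

## 5. Nilpotency and exact linearization

Fix $0\ne f\in F$, and assume $F=k(f,Df,\dots)$. The span of the $D^jf$ over $k$ is finite-dimensional if and only if
$$f(t)=\sum_{\lambda\in\Lambda}p_\lambda(t)\,e^{\lambda t},\qquad 0\ne p_\lambda\in C[t],\tag{3}$$
for some finite $\Lambda\subseteq k$. Some $D^jf$ vanishes if and only if (3) holds with $\Lambda=\{0\}$.

### 5.1 Leading exponents

Suppose that (3) holds. Let $X$ be the additive group generated by $\Lambda$, and fix any total group order on $X$. The field $L=C(t,e^{\lambda t}:\lambda\in X)$ contains $F^+$.

The monomials $t^ne^{\lambda t}$ are linearly independent over $C$. Order them lexicographically by $(\lambda,n)$. Every nonzero $\xi\in L$ then has a *leading exponent* $(\lambda,n)$, and this defines a valuation. The ideal $\mathfrak m$ consists of $0$ and the elements with leading exponent below $(0,0)$, and $\mathcal O=C+\mathfrak m$. Put $\theta=tD$.

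**Lemma 5.1.** *Given $0\ne h\in F^+$, one can compute a finite set $\operatorname{Exp}(h)\subseteq k\times\mathbb Z$ such that, if (3) holds, it contains the leading exponent of $h$ for every order on $X$.*

*Proof.* If $\xi\ne0$ has leading exponent $(\lambda,n)$, then
$$\theta\xi/\xi\in\lambda t+n+\mathfrak m,\qquad\partial_i\xi/\xi\in\mathcal O.\tag{4}$$
Indeed, a finite sum of monomials has the form $c\,t^ne^{\lambda t}(1+\varepsilon)$, with $\varepsilon$ a finite sum of monomials in $\mathfrak m$. Both $\theta$ and $\partial_i$ map such an $\varepsilon$ into $\mathfrak m$. This proves (4) for finite sums, and quotients follow by subtraction.

Formula (4) gives (E1) and (E2) for the derivations $\partial_1,\dots,\partial_r,\theta$. Lemma 2.1 gives (E3). So we have an expansion of $(F^+,\theta)$. By (4), we may take
$$\operatorname{Exp}(h)=\{(\lambda,n):\ \lambda\in\operatorname{Lim}_\theta(Dh/h),\ \ n\in\mathbb Z\cap\operatorname{Lim}_\theta(\theta h/h-\lambda t)\}.\qquad∎$$

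**Theorem 5.2 (nilpotency).** *It is decidable whether $D^jf=0$ for some $j$.*

*Proof.* If $f(t)$ is a polynomial of degree $m$, then $(0,m)\in\operatorname{Exp}(f)$. So it suffices to test $D^{m+1}f=0$ for the finitely many $m\ge0$ with $(0,m)\in\operatorname{Exp}(f)$. ∎

### 5.2 A finite search tree

Lemma 5.1 locates the extreme points of $\Lambda$. The remaining exponents could have large denominators, and the next lemma limits this.

For a sequence $\lambda_1,\lambda_2,\dots$, put $X_j=\mathbb Z\lambda_1+\dots+\mathbb Z\lambda_j$ and $X_0=0$. Call $j$ a *jump* if $\lambda_j\notin X_{j-1}$.

**Lemma 5.3.** *Let $y=u_1+u_2+\cdots$ have nonzero terms with exponents $\lambda_1>\lambda_2>\cdots$, in either of the following settings.*

1. *The sum is finite, $u_j\in C[t]e^{\lambda_jt}$, and $\delta=d/dt$.*
2. *The sum is a Puiseux series in $1/h$ over an extension of $k$, with $u_j=c_jh^{\lambda_j}$, and $\delta=h\,d/dh$.*

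*If $P(y,\delta y,\dots,\delta^ry)=0$ for a nonzero polynomial $P$ over $k$ of degree $\Delta$, then there are at most $\Delta(r+1)$ jumps.*

The proof is in Appendix A.1.

**Theorem 5.4 (exact linearization).** *It is decidable whether the $D^jf$ span a finite-dimensional space over $k$.*

*Proof.* Compute an algebraic relation among $f,\dots,D^rf$, and let $\Delta$ be its degree. Let $\Pi$ be the set of rational convex combinations of the first components of the elements of $\operatorname{Exp}(f)$. Membership in $\Pi$ is decidable, and $\Pi$ meets every finitely generated subgroup of $k$ in a finite set.

We build a tree whose nodes are the finite sequences $(\lambda_1,n_1),\dots,(\lambda_s,n_s)$, with $n_j\ge0$, that satisfy the conditions below. Here $f_0=f$ and $f_j=(D-\lambda_j)^{n_j+1}f_{j-1}$.

- For each $j$, we have $f_{j-1}\ne0$ and $(\lambda_j,n_j)\in\operatorname{Exp}(f_{j-1})$.
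- The $\lambda_j$ are distinct and belong to $\Pi$.
- There are at most $\Delta(r+1)$ jumps.

The tree is finitely branching. Along an infinite branch, the $\lambda_j$ would be infinitely many points of $\Pi$ in one finitely generated group, which is impossible. By König's lemma the tree is finite, so we can compute it. The algorithm answers yes if some node has $f_s=0$. A positive answer is clearly correct.

Conversely, suppose that (3) holds. Each vertex of the convex hull of $\Lambda$ in $X\otimes\mathbb Q$ is the largest element of $\Lambda$ for some order. So $\Lambda\subseteq\Pi$ by Lemma 5.1.

Now fix one order, list $\Lambda$ as $\lambda_1>\dots>\lambda_s$, and let $n_j=\deg p_{\lambda_j}$. The operator $(D-\lambda_j)^{n_j+1}$ kills the $j$th term of (3) and preserves the degrees of the others. Hence $f_{j-1}$ has leading exponent $(\lambda_j,n_j)$. By Lemmas 5.1 and 5.3 this sequence is a node, and $f_s=0$. ∎

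**Corollary 5.5.** *Local nilpotency and local finiteness are decidable for derivations of $k[x_1,\dots,x_n]$, and more generally of any finitely generated domain over $k$.*

*Proof.* By the Leibniz rule, each property holds if and only if it holds for the generators. ∎

In the locally finite case, the matrix of $D$ on the span of the $D^jx_i$ gives the linear system.

## 6. Rational orbits

Let $D\ne0$, and let $C_0=\ker D$ be the field of first integrals. The system has *rational orbits* if $C_0$ has transcendence degree $r-1$ and the function field $F/C_0$ has genus zero.

Until Theorem 6.5 we assume that this is the case. Our procedures do not use $C_0$, and they halt whether or not the assumption holds.

Fix $x\in F$ with $Dx\ne0$, and rescale $D$ so that $Dx=1$. We want to bound $N=[F:C_0(x)]$. Places and differentials will now be those of the curve $F\overline{C_0}$ over $\overline{C_0}$. In particular $dh=Dh\,dx$.

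Suppose that $h\in F$ has a pole of order $e$ at a place. The completion at that place is $\overline{C_0}((h^{-1/e}))$, and $\theta_h=(h/Dh)D$ acts on it as $h\,d/dh$. Together with $\theta_h$, take a basis of the $k$-derivations of $C_0$, acting on coefficients. This is an expansion of $(F,\theta_h)$. Conditions (E1) and (E2) are immediate, and (E3) is checked on $h$ and a transcendence basis of $C_0$.

For $0\ne z\in F$, let $\deg z=-\operatorname{ord}(z)/e$ be its leading exponent in $h$. This is the residue of $\theta_hz/z$, so
$$\deg z\in\operatorname{Lim}_{\theta_h}(\theta_hz/z).\tag{5}$$

**Lemma 6.1.** *Given $h$, one can compute a finite set that contains the order of each pole of $h$.*

The proof is in Appendix A.2.

At each place, let $a\ge0$ be the pole order of $x$, and let $b$ be the order of $dx$. Summing over all places gives $\sum a=N$ and $\sum b=-2$.

**Lemma 6.2 (template).** *One can compute a finite-dimensional $k$-subspace $V\subseteq F$ that contains an element $g$ with the following property. At every place, $g\,dx$ has at most a simple pole, with residue $2a+Nb$.*

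*Proof.* The divisor with coefficients $2a+Nb$ is defined over $C_0$ and has degree zero. Since the genus is zero, it is the divisor of some $\tau\in F$. Put $g=D\tau/\tau$. Then $g\,dx=d\tau/\tau$ has the required poles and residues.

Take a normal projective variety with function field $F$. For a prime divisor $Z$ with local equation $\pi$, let $m_Z\ge0$ be the least integer with $D\mathcal O_Z\subseteq\pi^{-m_Z}\mathcal O_Z$. Only finitely many $m_Z$ are nonzero, and they are computable. Writing $\tau$ as a power of $\pi$ times a unit shows that $g$ has a pole of order at most $m_Z+1$ along $Z$.

Suppose that $m_Z=0$ and $g$ has a pole along $Z$. Then $\operatorname{ord}_Z\tau\ne0$ and $D\pi$ is a unit. Consequently no element of nonzero order along $Z$ is killed by $D$. So $\operatorname{ord}_Z$ is trivial on $C_0$ and defines a place of $F/C_0$. At that place $dx=d\pi/D\pi$ has order zero. Since $\tau$ has nonzero order there, $x$ must have a pole.

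We may therefore take for $V$ the functions with poles bounded by $\sum(m_Z+1)Z$. The sum runs over those $Z$ for which $m_Z>0$ or $x$ has a pole. ∎

Fix a basis of $V$. Call a place *special* if $x$ or some basis element has a pole there. Its *type* is the tuple $(W,\ell,a,b)$. Here $W$ is the space of all $w\in V$ such that $w\,dx$ has at most a simple pole at the place, with residue in $k$. The map $\ell:W\to k$ gives this residue.

**Lemma 6.3.** *One can compute a finite list that contains the type of every special place.*

*Proof.* We describe a computation that makes boundedly many choices, each from a computable finite set. The list consists of its outcomes.

Choose an element $h$, either $x$ or a basis element, with a pole at the place. Choose its pole order $e$ by Lemma 6.1. With $u=h/Dh$ we have $dx=u\,dh/h$. So $a$ and $b$ are determined by $e$, $\deg x$ and $\deg u$, and we choose the last two by (5). Moreover, $w\,dx$ has at most a simple pole if and only if $uw\in\mathcal O$. In that case its residue is $-e$ times the value of $uw$ at the place.

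Start with $U=V$, and let $w_1,\dots,w_s$ be a basis of $U$. Choose whether all the $uw_i$ lie in $\mathcal O$. If they do not, choose a basis element $w_l$ of least order. Then choose the centre of $(w_i/w_l)_i$ by Theorem 4.1. The linear forms that vanish on this centre give the proper subspace of $U$ consisting of the elements of larger order than $w_l$. This subspace contains $W$. Replace $U$ by it and repeat.

After at most $\dim V$ rounds, all the $uw_i$ lie in $\mathcal O$. Choose their centre by Theorem 4.1. The linear forms that are constant on it give $W$, and their values, multiplied by $-e$, give $\ell$. ∎

**Proposition 6.4.** *One can compute an integer $B(x)$ such that $N\le B(x)$ whenever the system has rational orbits.*

*Proof.* For each subset $T$ of the list of types, consider the following linear system in the unknowns $w\in V$ and $\nu\in k$:
$$w\in W,\qquad\ell(w)=2a+\nu b\qquad\text{for all }(W,\ell,a,b)\in T.\tag{6}$$
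If it is solvable, record the value of $\nu$ in one solution. Let $B(x)$ be the largest positive integer recorded, or $1$ if there is none.

Let $T$ be the set of types that actually occur. Then $(g,N)$ solves (6). At a place that is not special, $a=0$ and $w\,dx$ is regular for every $w\in V$. Taking $w=g$ shows that $b=0$ there too. So for any solution $(w,\nu)$, the form $w\,dx$ has residue $2a+\nu b$ at every place. The residue theorem gives $2N-2\nu=0$. Hence $N$ is recorded. ∎

**Theorem 6.5 (rationality).** *It is decidable whether a system has rational orbits. It is also decidable whether the behaviour $f(t)$ of a given element is a rational function of $t$.*

*Proof.* Let $B$ be the maximum of $B(z)$ over the generators $z$ of $F$ with $Dz\ne0$, and let $x$ be one of these generators. If the orbits are rational, each generator $z$ satisfies a relation with $x$ over $C_0$, of degree at most $B$ in each variable. Test this by the Wronskian of the monomials $x^iz^j$ with $i,j\le B$.

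If some test fails, answer no. Otherwise compute the relations, and let $C_1\subseteq C_0$ be the field generated over $k$ by their coefficients. As $x$ is transcendental over $C_0$, the field $F$ is finite over $C_1(x)$, and $C_0$ is the algebraic closure of $C_1$ in $F$. It remains to compute the genus of $F/C_1$.

For the second assertion, assume $Df\ne0$ and $F=k(f,Df,\dots)$. Compute $B=B(f)$ in the system $(F^+,D)$, and let $C_0$ now denote the constants of $F^+$. If $f(t)$ is rational, the Wronskian criterion gives $f\in C_0(t)$, hence $F^+=C_0(t)$. This system has rational orbits, so $f$ has degree at most $B$ in $t$. Thus $f(t)$ is rational if and only if the Wronskian of $1,t,\dots,t^B,f,tf,\dots,t^Bf$ vanishes. ∎

## 7. Examples

### 7.1 Example 1: fixed and varying exponents

Consider $x\ddot x=\kappa\dot x^2$, and put $g=\theta x/x$ with $\theta=tD$. Then
$$\theta g=g+(\kappa-1)g^2.$$
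If $\kappa\in k\setminus\{1\}$, the condition $\theta g\in\mathfrak m$ leaves the limits $0$ and $1/(1-\kappa)$. For $\kappa=1-1/m$, the general solution is indeed $c(t-t_0)^m$.

Now make $\kappa$ a variable with $D\kappa=0$. There are polynomial solutions of every degree, and $\theta g=0$ defines a whole curve. With $A=1+2(\kappa-1)g$, a relation of the form (2) is
$$dg=\frac{g}{\theta g}\,d(\theta g)-\frac{g^2}{2(\theta g)^2}\bigl(d(\theta^2g)-A\,d(\theta g)\bigr).$$
The coefficient of $d(\theta^2g)$ can stay bounded as $\theta g\to0$ only if $g\to0$. So this relation excludes the degrees that belong to special solutions only.

### 7.2 Example 2: counting by residues

Let $\dot x=px$ and $\dot y=qy$, with $p$ and $q$ coprime positive integers. The orbits are the curves $y^p=cx^q$. At the place over $x=0$ we have $(a,b)=(0,p-1)$. At the place over $x=\infty$ we have $(a,b)=(p,-p-1)$.

For $w=\gamma/x$, the conditions in (6) read
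$$\gamma p=\nu(p-1),\qquad-\gamma p=2p-\nu(p+1).$$
They give $\nu=p$, which is the degree of $x$ on the orbit.

## 8. Conclusion, further and related work

We have given algorithms that recognize polynomial, linearizable and rational general solutions in any dimension. All of them derive from one finite relation among the differentials of successive Lie derivatives.

### 8.1 Directions for further work

We have not estimated the complexity of the algorithms. Our bounds depend on the coefficients of the system, and the examples show that this is unavoidable in general. We do not know whether the nilpotency index of a derivation of $k[x_1,\dots,x_n]$ can be bounded in terms of $n$ and its degree alone.

Our results concern the general solution. Condition (E3) is not available for a single prescribed initial value. We also do not solve Poincaré's problem in positive genus, since Lemma 6.2 needs divisors of degree zero to be principal.

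### 8.2 Related work

The use of chains generated by Lie derivatives also appears in Boreale [3], and goes back to Novikov and Yakovenko [15]. Boreale also gives a sufficient condition for his linearization to be exact, namely that the Lie derivatives involve finitely many monomials. Theorem 5.4 decides this condition. Belabbas and Chen [2] give a structural sufficient condition for exact linearization.

The closest earlier work on Corollary 5.5 is in two variables. Bass and Meisters [1] classify polynomial flows in the plane, and van den Essen [6] gives effective criteria. Those arguments rely on the structure of plane automorphisms, whereas ours use no classification.

Rational general solutions of first-order equations are treated by Feng and Gao [8] and by Vo, Grasegger and Winkler [18]. For planar systems, the method of Ngô and Winkler [14] requires a degree bound for invariant curves. Pereira and Svaldi [16] study algebraic integration in bounded genus on surfaces, and Lins Neto [13] shows that local data do not bound degrees in general. By contrast with our results, natural questions about the existence of *special* solutions are undecidable, as shown by Denef and Lipshitz [5].

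Several ingredients are classical. The operator in Lemma 3.2 is a form of the variational equation, whose exponents are those of Kovalevskaya [19]. The dimension count in Theorem 4.1 is in the spirit of Sard theorems for generalized critical values [12]. Appendix A adapts the Newton polygon method of Grigoriev and Singer [11] and Cano [4]. Lemma 6.2 is a variant of Darboux's bound on cofactors.

## Appendix A. Proofs

### A.1 Proof of Lemma 5.3

Let $R_\lambda$ be the space of terms of exponent $\lambda$, that is, $C[t]e^{\lambda t}$ or the constant multiples of $h^\lambda$. Then $R_\lambda R_\mu\subseteq R_{\lambda+\mu}$ and $\delta R_\lambda\subseteq R_\lambda$.

For a polynomial $Q(Y_0,\dots,Y_r)$, write $Q\langle z\rangle=Q(z,\delta z,\dots,\delta^rz)$. Write $Q(z+Y)$ for the result of substituting $\delta^iz+Y_i$ for $Y_i$. Put $P_j=P(u_1+\dots+u_j+Y)$. The exponents in the coefficients of $P_j$ belong to $X_j$.

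A term of degree $d$ with coefficient in $R_\mu$ has *$\lambda$-weight* $\mu+d\lambda$. Let $Q_j$ be the part of $P_{j-1}$ of largest $\lambda_j$-weight, and let $n_j$ be its degree. Taking the top component in $P_{j-1}\langle u_j+u_{j+1}+\cdots\rangle=0$ gives $Q_j\langle u_j\rangle=0$.

Translation by $u_j$ is invertible and respects $\lambda_j$-weight. So the part of $P_j$ of largest $\lambda_j$-weight is $Q_j(u_j+Y)$, which has no constant term. Let $H_j$ be its homogeneous part of lowest degree $d_j$. Then $1\le d_j\le n_j\le\Delta$.

Since $\lambda_{j+1}<\lambda_j$, every other term of $P_j$ of degree at least $d_j$ has smaller $\lambda_{j+1}$-weight than $H_j$. Hence $n_{j+1}\le d_j$. If equality holds, then $H_j$ is the part of $Q_{j+1}$ of top degree.

The indices thus fall into at most $\Delta$ consecutive blocks on which $n_j$ is constant. Consider a block with $n_j=n$, and an index $j$ in it that is not its last. Then $d_j=n$, so $Q_j(u_j+Y)=H_j$. Therefore $H_j$ is the top-degree part of both $Q_j$ and $Q_{j+1}$. It follows that $H_j=H$ is the same for all these $j$, and that $Q_j=H(Y-u_j)$.

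The coefficients of $H$ lie in a single $R_\mu$, with $\mu\in X_{j-1}$. The part of $Q_j$ of degree $n-1$ is
$$-\sum_{i=0}^r(\delta^iu_j)\,\frac{\partial H}{\partial Y_i}.$$
If this is nonzero, the exponent $\mu+\lambda_j$ occurs in $P_{j-1}$, so $j$ is not a jump. If it is zero, then $u_j$ satisfies a nonzero linear differential equation of order at most $r$ that depends only on $H$. To obtain that equation, take the coefficient of a fixed monomial occurring in some $\partial H/\partial Y_i$.

The $u_j$ are linearly independent over the constants, so the second case occurs at most $r$ times in the block. Allowing for its last index, each block contains at most $r+1$ jumps. ∎

### A.2 Proof of Lemma 6.1

If $Dh=0$ there are no poles. Otherwise put $\theta=\theta_h$, and let $y$ be a nonzero generator of $F$. At a pole of $h$, expand
$$y=\sum_jc_jh^{\lambda_j},\qquad c_j\ne0,\quad\lambda_1>\lambda_2>\cdots.$$
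It suffices to compute a common denominator for the $\lambda_j$ that is valid at all poles. Indeed, if all generators lie in $\overline{C_0}((h^{-1/e'}))$, then the pole order $e$ divides $e'$.

Compute a nonzero polynomial $P$ over $k$, of least degree $\Delta$, with $P\langle y\rangle=0$, in the notation of A.1 with $\delta=\theta$. The elements $S_i=(\partial P/\partial Y_i)\langle y\rangle$ are not all zero. Let $\sigma$ be the largest of their degrees in $h$. Let $M\ge\sigma$ be the largest degree of a partial derivative of $P$, of any positive order, evaluated at $y$. Put $J(\lambda)=\sum_is_i\lambda^i$, where $s_i$ is the coefficient of $h^\sigma$ in $S_i$.

By (5), $\sigma$ and $M$ range over computable finite sets. So do the rational roots of $J$. To see this, choose $l$ with $s_l\ne0$. Such a root satisfies $\sum_iz_i\lambda^i=0$ at every point $z$ of the centre of $(S_i/S_l)_i$. We have $z_l=1$ on this centre, and Theorem 4.1 lists the possible centres. We can therefore compute a rational number $\lambda_*$ that, at every pole, is smaller than $\sigma-M$ and than all rational roots of $J$.

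We claim that $j$ is not a jump when $\lambda_j<\lambda_*$. Let $y_{<j}$ be the sum of the first $j-1$ terms of $y$. Note that $\lambda_j<0$ and $M+\lambda_j<\sigma$. Taylor's formula at $y$ gives
$$\frac{\partial P}{\partial Y_l}\langle y_{<j}\rangle=s_lh^\sigma+\text{lower terms},\qquad P\langle y_{<j}\rangle=-J(\lambda_j)\,c_j\,h^{\sigma+\lambda_j}+\text{lower terms}.$$
All exponents on the left-hand sides lie in $X_{j-1}$. Hence $\sigma$ and $\sigma+\lambda_j$ do, and so does $\lambda_j$. This proves the claim.

Finally, put $y_0=y$ and $y_j=(\theta-\lambda_j)y_{j-1}$. Then $\lambda_j=\deg y_{j-1}$, so $\lambda_j\in\operatorname{Lim}_\theta(\theta y_{j-1}/y_{j-1})$ by (5). Form the tree of all decreasing sequences of rationals, bounded below by $\lambda_*$, that satisfy these conditions with $y_{j-1}\ne0$ and have at most $\Delta(r+1)$ jumps.

This tree is finitely branching. It has no infinite branch, because finitely generated subgroups of $\mathbb Q$ are discrete. So it is finite and computable. By Lemma 5.3, the actual exponents that are at least $\lambda_*$ form a node. By the claim, a common denominator for all nodes is a common denominator for all the $\lambda_j$. ∎
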